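\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title{The cone theorem for proper morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\NE}{\overline{NE}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}

\begin{document}

\begin{abstract}
We prove the cone theorem for a normal pair $(X,B)$ with arbitrary
singularities and a proper morphism $X\to S$ which need not be
projective. The space $X$ may be an algebraic space, and its cone of
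curves may contain lines.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}

The cone theorem for pairs with arbitrary singularities, due to Ambro
\cite{ambro} and Fujino \cite[Theorem 1.1]{fujino}, is a statement
about projective morphisms. We extend it to all proper morphisms.

To measure curves, we borrow an ample divisor from a projective cover.
Let $X$ be an algebraic space proper over a variety $S$. By Chow's
lemma there is a surjective $S$-morphism $\gamma:W\to X$ from a scheme
projective over $S$. Let $H$ be a relatively ample $\R$-divisor on
$W$. For a curve $C$ in a fiber of $X\to S$, put
$$
\|C\|=\inf\left\{\frac{H\cdot\Gamma}{\deg(\Gamma/C)}\ \Big|\
\text{$\Gamma\subset W$ is a curve with $\gamma(\Gamma)=C$}\right\}.
$$
We call any function of this form a {\em degree function} on $X$. It is
positive, as one sees by comparing $H$ with the pull-back of an ample
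divisor on $C$. If $X$ is projective over $S$, we may take $W=X$, and
then $\|C\|=H\cdot C$.

\begin{thm}[cf.~Sections \ref{sec-nef}, \ref{sec-cone}, and
\ref{sec-length}]\label{main}
Let $X$ be an $n$-dimensional normal algebraic space over $\mathbb C$,
let $B$ be an effective $\R$-divisor such that $\omega=K_X+B$ is
$\R$-Cartier, and let $\pi:X\to S$ be a proper morphism to a variety.
All curves below are integral and contracted by $\pi$.
\begin{itemize}
\item[(1)] For every degree function on $X$, the cone $\NE(X/S)$ is the
closed convex cone spanned by
\begin{itemize}
\item[(i)] the curves $C$ with $\omega\cdot C+\|C\|>0$,
\item[(ii)] the curves in the non-lc locus $\Nlc(X,B)$, and
\item[(iii)] the rational curves $C$ with $\omega\cdot C+\|C\|\leq 0$.
\end{itemize}
\item[(2)] There are countably many rational curves $C_j$ with
$\omega\cdot C_j<0$ such that
$$
\NE(X/S)=\overline{\NE(X/S)_{\omega\geq 0}+\NE(X/S)_{\Nlc(X,B)}
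+\textstyle\sum_j\R_{\geq 0}[C_j]}.
$$
Here $\NE(X/S)_{\Nlc(X,B)}$ is the closed cone spanned by the curves in
$\Nlc(X,B)$.
\item[(3)] Assume that $\omega\cdot C=0$ for every rational curve $C$
with $-[C]\in\NE(X/S)$. Then the curves in {\em (2)} can be chosen with
$0<-\omega\cdot C_j\leq n+1$.
\item[(4)] Assume that $\NE(X/S)$ contains no line. Let $R_j$ be the
$\omega$-negative extremal rays not contained in
$\NE(X/S)_{\Nlc(X,B)}$. Then
$$
\NE(X/S)=\NE(X/S)_{\omega\geq 0}+\NE(X/S)_{\Nlc(X,B)}+\sum R_j.
$$
Each $R_j$ is spanned by a rational curve $C$ with
$0<-\omega\cdot C\leq n+1$. If $A$ is positive on
$\NE(X/S)\setminus\{0\}$, then only finitely many $R_j$ are
$(\omega+A)$-negative.
\end{itemize}
If $(X,B)$ is log canonical, the following statements also hold.
\begin{itemize}
\item[(5)] Let $Q$ be a $\pi$-nef Cartier divisor. Then either
$\omega+(n+1)Q$ is $\pi$-nef, or there is a rational curve $C$ with
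$Q\cdot C=0$ and $\omega\cdot C<0$.
\item[(6)] Let $H\geq 0$ be an $\R$-Cartier $\R$-divisor such that
$(X,B+H)$ is log canonical and $\omega+H$ is $\pi$-nef. Let $\lambda$
be the least $t\geq 0$ such that $\omega+tH$ is $\pi$-nef. If
$\lambda>0$, then there is a rational curve $C$ with $\omega\cdot C<0$
and $(\omega+\lambda H)\cdot C=0$.
\end{itemize}
\end{thm}

When $\pi$ is projective, (4) and (6) amount to parts (1), (2), (3),
(5), and (6) of \cite[Theorem 1.1]{fujino}, with the optimal constant
$n+1$ in place of $2n$. In that case the constant is due to Jovinelly,
Lehmann, and Riedl \cite{jlr}, and to their joint work with Fujino
\cite{fjlr} for non-lc pairs. We use their bound as an input.

Part (1) is the main result. Without projectivity one can have
$\NE(X)=N_1(X)$, even for a smooth toric threefold \cite{fp}. This is
the obstacle noted in \cite[Remark 16.3]{fujino}. In that situation
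$\NE(X)_{\omega\geq 0}$ contains a half-space, and a formula of the
classical shape (2) asserts at most the existence of one curve.
Part (1) imposes its inequality on individual curves instead of on
their sums. It therefore says much more: the curves (i), (ii), and
(iii) positively span all of $N_1(X)$. Here is one consequence.

\begin{cor}\label{cor-big}
In {\em Theorem \ref{main}}, assume that $-\omega$ is $\pi$-big. Write
$-\gamma^*\omega\equiv H+G$, where $\gamma:W\to X$ is a resolution with
$W$ projective over $S$, $H$ is ample over $S$, and $G\geq 0$. Then
$\NE(X/S)$ is the closed cone spanned by the rational curves and the
curves in $\gamma(\Supp G)\cup\Nlc(X,B)$.
\end{cor}

We do not extend the whole of \cite[Theorem 1.1]{fujino}. We obtain no
bound for lengths without the hypothesis in (3), and we claim no
contraction theorem. See Section \ref{sec-final}.

Let us review the earlier work on non-projective spaces. Bonavero
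\cite[\S 3.2.1.2]{bonavero} pointed out that no cone theorem was known
for Moishezon manifolds, and asked whether a non-nef canonical divisor
is negative on some rational curve. A positive answer is a very special
case of (2). The results of \cite[Corollary 1.4.6]{bchm} and of
Villalobos-Paz \cite{vp} produce rational curves on non-projective
spaces with mild singularities. For example, a non-projective Moishezon
manifold contains a rational curve $C$ with $-[C]\in\NE(X)$. Hacon, Li,
and Xie \cite{hlx} prove a K\"ahler criterion of this kind in Fujiki's
class $\mathcal C$. As in \cite{bchm} and \cite{vp}, we run minimal
model programs on a projective resolution. We also have to control the
sign of a given divisor on the resulting curves, and to allow non-lc
pairs. The latter are needed in our proof of (1) even when $X$ is
smooth and $B=0$.

Several other ideas are borrowed. The induction in Section
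\ref{sec-neg} is a numerical counterpart of the one by which Xu
\cite{xu} and Chen--Tseng \cite{ct} construct free rational curves in
the smooth locus of a klt Fano variety. We do not use their theorems.
The iteration in Section \ref{sec-nef} is modeled on Siu's proof of the
invariance of plurigenera \cite{siu}, and its gluing step imitates the
maximum of two plurisubharmonic weights. Finding rational curves by
adjunction to a non-klt center is a familiar method; see, for example,
\cite{ch}.

The paper is arranged as follows. Section \ref{sec-warm} treats an easy
case, and Section \ref{sec-pre} fixes notation and quotes known
results. Section \ref{sec-neg} proves a negativity lemma which tests
only rational curves. Section \ref{sec-adj} introduces a class of
sub-pairs suited to adjunction. Section \ref{sec-nef} proves a nefness
criterion for them, which gives (5). We prove (1) and (2) in Section
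\ref{sec-cone}, and (3), (4), and (6) in Section \ref{sec-length}.
Section \ref{sec-final} describes what remains open.

The base field is $\mathbb C$.

\section{A warm-up}\label{sec-warm}

Let $X$ be a smooth proper algebraic space such that $K_X$ is big and
is non-negative on all rational curves. We explain why $K_X$ is nef.

Take a birational morphism $f:Y\to X$ with $Y$ smooth and projective,
and write $K_Y=f^*K_X+E$. Let $Y'$ be a minimal model of $Y$, and let
$p$ and $q$ be the maps from a common resolution to $Y$ and $Y'$. Put
$$
F=q^*K_{Y'}-p^*f^*K_X.
$$
Then $q_*F\geq 0$, and $F\cdot C\leq 0$ for every rational curve $C$
contracted by $q$. Theorem \ref{negativity} below gives $F\geq 0$. On
the other hand, $F$ is nef over $X$, and it is exceptional over $X$
because $F\leq p^*E$. So $F=0$ by the usual negativity lemma, and $K_X$
is nef.

For Theorem \ref{main} (1), we must prove in the same way that a more
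general divisor $D$ is nef. We will reduce to the case
$cD\equiv K_X+G$ with $G\geq 0$, but we have no control over the
singularities of $G$. So the single minimal model program above has to
be replaced by an infinite sequence of programs for klt pairs.

\section{Preliminaries}\label{sec-pre}

We follow \cite{km} and \cite{fujino} for singularities of pairs.

\begin{say}[Conventions]
Algebraic spaces are separated and of finite type, and normal ones are
irreducible. On a space proper over $S$, a {\em curve} is an integral
curve mapped to a point of $S$. The words nef, ample, big, and
pseudo-effective, and the symbol $\equiv$, refer to $S$ unless another
base is named. A divisor is {\em nef on} a closed subset if it is
non-negative on the curves in that subset. Pull-backs are taken in
$\Pic\otimes\R$ when necessary. For $D=\sum d_jD_j$, we write
$D^{>1}=\sum_{d_j>1}d_jD_j$, and we define $D^{>0}$ and $D^{<0}$
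similarly.
\end{say}

\begin{say}[Sub-pairs]\label{subpair}
A {\em smooth sub-pair} $(Y,B_Y)$ consists of a smooth variety $Y$
projective over $S$ and an $\R$-divisor $B_Y$ with simple normal
crossing support and arbitrary coefficients. A {\em higher model} of it
is a smooth sub-pair $(Y_1,B_{Y_1})$ with a birational $S$-morphism
$\mu:Y_1\to Y$ such that $K_{Y_1}+B_{Y_1}=\mu^*(K_Y+B_Y)$. Note that
$\mu$ maps $\Supp B_{Y_1}^{>1}$ into $\Supp B_Y^{>1}$.

A {\em covering family} of a subvariety $T$ is a set of numerically
equivalent curves in $T$ whose union is dense in $T$. Suppose that a
divisor $D$ is negative on a curve $\Gamma\subset Y$. On every
sufficiently high model there is a subvariety $T$ of codimension at
most one which maps onto $\Gamma$. General complete intersection curves
on $T$ form a covering family on which $D$ is negative.

In the setting of Theorem \ref{main}, Chow's lemma and resolution of
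singularities give a smooth sub-pair $(Y,B_Y)$ and a birational
morphism $f:Y\to X$ with $K_Y+B_Y=f^*\omega$. We call it a
{\em projective resolution} of $(X,B)$. Then $B_Y^{<0}$ is
$f$-exceptional and $f(\Supp B_Y^{>1})=\Nlc(X,B)$.
\end{say}

\begin{say}[Results on projective morphisms]\label{known}
Let $W$ be a normal $\Q$-factorial variety, projective over a
quasi-projective base. We use the following facts.
\begin{itemize}
\item[(A)] Let $\Theta\equiv K_W+\Gamma$, where $(W,\Gamma)$ is klt and
$\Gamma$ is big. Then a $\Theta$-minimal model program with scaling
ends with a minimal model or a Mori fiber space
\cite[Corollary 1.4.2]{bchm}. This applies to $K_W+\Delta+N$ if
$(W,\Delta)$ is klt and $N$ is nef and big, or if $(W,\Delta)$ is dlt
and $N$ is ample.
\item[(B)] Let $(W,\Delta)$ be lc and let $R$ be a
$(K_W+\Delta)$-negative extremal ray. Then $R$ is spanned by a rational
curve $C$ with $-(K_W+\Delta)\cdot C\leq\dim W+1$, and the
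positive-dimensional fibers of its contraction are covered by rational
curves (\cite{jlr}, \cite[Theorem 2.1 and Corollary 2.3]{fjlr}). A line
bundle of degree zero on $R$ descends along the contraction
\cite[Theorem 1.1]{fujino}.
\item[(C)] If $W$ is klt and $\widetilde W\to W$ is a projective
resolution, then every curve on $W$ is the birational image of a curve
on $\widetilde W$ \cite[Corollary 1.10]{hm}.
\end{itemize}
\end{say}

\begin{say}[Nefness in codimension one]\label{codim-one}
Let $Y$ be smooth and projective over some base. A class is {\em nef in
codimension one} if it is a limit of classes each of which is
non-negative on all curves not contained in some closed subset of
codimension at least two. Such a class is non-negative on any covering
family of a subvariety of codimension at most one.

If $\mu:W\to Y$ is projective and birational and $P$ is nef, then
$\mu_*P$ is nef in codimension one, since $\mu^*\mu_*P-P$ is effective
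and exceptional. In particular, if $Y\dashrightarrow Y'$ is a minimal
model of $\Theta$, then $\Theta-N$ is nef in codimension one for some
$N\geq 0$ whose components are all contracted on $Y'$.
\end{say}

\begin{lem}\label{exceptional}
Let $u:Y\to Z$ be a projective birational morphism from a smooth
variety to a normal quasi-projective variety. Let $E\geq 0$ be
$u$-exceptional and let $H$ be any $\R$-divisor on $Y$.
\begin{itemize}
\item[(1)] If $E$ is nef in codimension one over $Z$, then $E=0$.
\item[(2)] For all sufficiently small $\varepsilon>0$, the following
holds. If $G\geq 0$ and $E-G+\varepsilon H$ is nef in codimension one
over $Z$, then $\Supp E\subset\Supp G$.
\end{itemize}
\end{lem}

\begin{proof}
By \cite[Lemma 3.6.2]{bchm}, a non-zero effective exceptional
$\R$-divisor $F$ has a component $T$ with a covering family of
$u$-contracted curves $C$ such that $F\cdot C<0$. This proves (1).

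Suppose that (2) fails for sequences $\varepsilon_k\to 0$ and $G_k$.
Put $F_k=(E-G_k)^{>0}$. Then $0\leq F_k\leq E$, and $F_k$ and $E$ have
the same coefficient along some component of $E$. So a subsequence
converges to some $F\neq 0$. Take $T$ and $C$ as above. For $k\gg 0$,
$T$ is a component of $F_k$, hence not of $(E-G_k)^{<0}$. Thus
$$
0\leq(E-G_k+\varepsilon_kH)\cdot C\leq(F_k+\varepsilon_kH)\cdot C<0,
$$
a contradiction.
\end{proof}

\section{Negativity lemma for rational curves}\label{sec-neg}

Over a klt base, the hypothesis of the negativity lemma
\cite[Lemma 3.39]{km} only needs to be checked on rational curves.

\begin{thm}\label{negativity}
Let $(Z,\Delta_Z)$ be a quasi-projective klt pair and let $u:W\to Z$ be
a projective birational morphism from a smooth variety. Let $F$ be an
$\R$-divisor on $W$ such that $u_*F\geq 0$ and $F\cdot C\leq 0$ for
every rational curve $C$ contracted by $u$. Then $F\geq 0$.
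\end{thm}

\begin{proof}
We use induction on $d=\dim Z$. If $d\leq 2$, every exceptional curve
is rational and the usual negativity lemma applies. Let $d\geq 3$.
Since the hypotheses are stable under pull-back, we may assume that $u$
is a log resolution. Let $E_j$ be its exceptional divisors.

\setcounter{step}{0}
\begin{step}
Put $\Delta=u^{-1}_*\Delta_Z+\sum E_j$. Over $Z$ we have
$K_W+\Delta\equiv\sum a_jE_j$ with all $a_j>0$. This class is a
positive multiple of the klt class
$K_W+\Delta-\varepsilon\sum a_jE_j$ for $0<\varepsilon\ll 1$. By (A)
there is a terminating $(K_W+\Delta)$-minimal model program
$$
W=W_0\dashrightarrow W_1\dashrightarrow\cdots\dashrightarrow W_m
$$
over $Z$. Every $(W_i,\Delta_i)$ is $\Q$-factorial and dlt, and
$W_m\to Z$ is small by the usual negativity lemma.

Let $F_i$ be the push-forward of $F$ to $W_i$. Then $F_m\geq 0$, and it
suffices to show that $F_{i+1}\geq 0$ implies $F_i\geq 0$. This is
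clear for a flip. So let $\varphi:W_i\to W_{i+1}$ be a divisorial
contraction, with extremal ray $R$ and exceptional divisor $E$. Write
$F_i=\varphi^*F_{i+1}+aE$. As $E\cdot R<0$, it is enough to prove that
$F_i\cdot R\leq 0$.
\end{step}

\begin{step}
Take a common resolution $p:\widetilde W\to W$, $q:\widetilde W\to W_i$
on which the strict transform $\widetilde E$ of $E$ is smooth. The
divisor $\Theta=p^*F-q^*F_i$ is $q$-exceptional, and it is non-positive
on the rational curves contracted by $q$. We claim that
$\Theta|_{\widetilde E}\geq 0$.

Cut $W_i$ by $d-2$ general hyperplanes and apply the surface case. It
follows that every component of $\Theta$ whose image in $W_i$ has
codimension two has non-negative coefficient. Only these components
contribute to the push-forward of $\Theta|_{\widetilde E}$ to $E$, so
this push-forward is effective. Since $E$ has coefficient one in
$\Delta_i$, the pair $(W_i,E)$ is plt. Hence $E$ is normal and carries
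a klt pair by adjunction. The claim now follows from the induction
hypothesis applied to $\widetilde E\to E$.
\end{step}

\begin{step}
By (B) there is a rational curve $C$ with $[C]\in R$ through a general
point of $E$. Its strict transform $\widetilde C$ lies in
$\widetilde E$ but not in $\Supp\Theta$. The image $p(\widetilde C)$ is
a point or a rational curve contracted by $u$. Therefore
$$
F_i\cdot C=p^*F\cdot\widetilde C-\Theta\cdot\widetilde C\leq 0,
$$
as required.\qedhere
\end{step}
\end{proof}

\section{Locally effective sub-pairs}\label{sec-adj}

Our induction on dimension passes from a smooth sub-pair to a component
of coefficient one. We need to remember that the negative coefficients
are exceptional on some model. It is enough to have such models
\'etale locally on $X$.

Let $X$ be a normal algebraic space proper over $S$. Fix a surjective
\'etale morphism $U\to X$ from an affine scheme. Let $(Y,B_Y)$ be a
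smooth sub-pair and let $f:Y\to X$ be any $S$-morphism. A {\em chart}
of $Y$ is a connected component $Y^\circ$ of $Y\times_XU$, equipped
with the pull-back $B^\circ$ of $B_Y$. There are finitely many charts,
and each is \'etale over $Y$ and projective over $U$.

\begin{defn}\label{def-eff}
We say that $(Y,B_Y)$ is {\em locally effective over $X$} if every
chart $Y^\circ$ is birational over $U$ to a normal variety $Y^\flat$,
projective over $U$, such that the discrepancy $a(P,Y^\circ,B^\circ)$
is $\leq 0$ for every prime divisor $P$ on $Y^\flat$.
\end{defn}

A projective resolution of $(X,B)$ is locally effective: take for
$Y^\flat$ a component of $U$. The property is preserved by passing to a
higher model and by adding an effective divisor to $B_Y$.

\begin{say}\label{flatten}
On every sufficiently high model, all the maps
$Y^\circ\dashrightarrow Y^\flat$ are morphisms. Indeed, by
\cite[Th\'eor\`eme 5.2.2]{rg} we can blow up $Y$ so that the closure of
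the graph of each of these maps becomes flat over $Y$, and this
persists on higher models. The graph is then finite and birational over
the smooth variety $Y^\circ$, hence isomorphic to it. On such a model,
$(B^\circ)^{<0}$ is exceptional over $Y^\flat$.
\end{say}

\begin{prop}[Adjunction]\label{adjunction}
Let $(Y,B_Y)$ be locally effective over $X$. Assume that, on every
chart, $-(K_Y+B_Y)$ is numerically equivalent over $U$ to a semi-ample
$\R$-divisor. Let $T$ be a component of $B_Y$ of coefficient one such
that $f(T)\not\subset f(\Supp B_Y^{>1})$, and put $B_T=(B_Y-T)|_T$.
Then $(T,B_T)$ is locally effective over $X$.
\end{prop}

\begin{proof}
Passing to a higher model does not change the discrepancies of
$(T,B_T)$. So we may assume that we are in the situation of
\ref{flatten}. Fix a chart of $T$ and the chart of $Y$ containing it.
We denote them again by $T$ and $Y$, and we work over $Y^\flat$ by
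means of $u:Y\to Y^\flat$.

Write $B_Y=\Delta+G-E$, where $G=B_Y^{>1}$ and $E=-B_Y^{<0}$. Then
$(Y,\Delta)$ is dlt, $E$ is $u$-exceptional, and
$u(T)\not\subset u(\Supp G)$. Let $A\equiv-(K_Y+B_Y)$ be semi-ample,
let $H\geq 0$ be an ample divisor not containing $T$, and let
$\varepsilon$ be as in Lemma \ref{exceptional} (2). By (A), a minimal
model program for
$$
K_Y+\Delta+A+\varepsilon H\equiv E-G+\varepsilon H
$$
ends with a $\Q$-factorial minimal model $Y'$. It contracts $E$, by
\ref{codim-one} and Lemma \ref{exceptional} (2).

It does not contract $T$. Otherwise, at the step where $T$ is
contracted, take a contracted curve through a general point of $T$.
This curve lies over the complement of $u(\Supp G)$ and is not
contained in the transform of $E+H$. So the transform of
$E-G+\varepsilon H$ is non-negative on it, which is absurd.

Let $T^\flat$ be the normalization of the transform of $T$ on $Y'$, and
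let $P$ be a prime divisor on $T^\flat$. The program depends only on
the numerical class of $A$. So we may now choose $A\geq 0$ not
containing the center of $P$ on $T$. The push-forward $B'+A'$ of
$B_Y+A$ to $Y'$ is effective. Since $K_Y+B_Y+A\equiv 0$, the negativity
lemma shows that $K_Y+B_Y+A$ and $K_{Y'}+B'+A'$ have the same pull-back
to a common resolution. Hence the coefficient of $P$ in the different
of $(Y',B'+A')$ on $T^\flat$ is
$$
-a(P,T,B_T+A|_T)=-a(P,T,B_T).
$$
The different of an effective divisor is effective
\cite[Section 14]{fujino}. Thus $a(P,T,B_T)\leq 0$.
\end{proof}

\section{Nefness theorem}\label{sec-nef}

We first prove a statement about a smooth sub-pair alone. The space $X$
will be used afterwards to remove the error term $F$.

\begin{prop}\label{iteration}
Let $S$ be affine and let $(Y,B_Y)$ be a smooth sub-pair of dimension
$d$. Let $Q$ be a nef Cartier divisor and let $D$ be an $\R$-divisor on
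$Y$. Assume that
\begin{itemize}
\item[(a)] $D-(K_Y+B_Y)-(d+1)Q$ is nef,
\item[(b)] $D$ is nef on $\Supp B_Y^{>1}$, and
\item[(c)] $D\cdot C\geq 0$ for every rational curve $C$ with
$Q\cdot C=0$.
\end{itemize}
Put $E=-B_Y^{<0}$. Then $D+F$ is nef in codimension one for some
$\R$-divisor $F$ with $0\leq F\leq E$.
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}
Choose a $\Q$-divisor $D'$ such that $D'-D$ is ample and numerically
small. Then choose a $\Q$-divisor $B'$ with the same support as $B_Y$
by decreasing every coefficient very slightly. Conditions (a), (b), and
(c) hold for $D'$ and $B'$, and the divisor in (a) is now ample. The
conclusion for $D$ follows from the conclusions for such approximations
by taking a convergent subsequence of the divisors $F$.

So we may assume that
$$
D=K_Y+\Delta+G-E+A+(d+1)Q,
$$
where all terms are $\Q$-divisors, $A$ is ample, $G=B_Y^{>1}$, and
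$(Y,\Delta)$ is klt. Fix an ample divisor $H$ such that $H+G$ is ample.
We prove the following for every integer $k\geq 0$.
\begin{itemize}
\item[$(*)_k$] There are a projective birational morphism $\mu:W\to Y$
from a smooth variety and a $\Q$-divisor $F\geq 0$ on $W$ such that
$\mu_*F\leq kE$ and $P=\mu^*(kD+H)+F$ is nef.
\end{itemize}
This suffices. Indeed, $D+\frac1kH+\frac1k\mu_*F$ is nef in codimension
one by \ref{codim-one}, and we can let $k\to\infty$ along a
subsequence. The statement $(*)_0$ holds with $W=Y$ and $F=0$. We
assume $(*)_k$.
\end{step}

\begin{step}
We absorb $G$ into the nef divisor. Blow up the ideal
$\mathcal O_W(-m\mu^*G)+\mathcal O_W(-mF)$ for a sufficiently divisible
$m$, resolve, and pull back $F$. We may then assume that $\mu$ is a log
resolution of $(Y,\Delta)$ and that
$$
\mu^*G=J+G_1,\qquad F=J+F_1,
$$
where $J,G_1,F_1\geq 0$ and $\Supp G_1\cap\Supp F_1=\emptyset$. Put
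$$
N=P+G_1=\mu^*(kD+H+G)+F_1.
$$
If a curve $C$ is not contained in $\Supp G_1$, the first expression
gives $N\cdot C\geq 0$. If $C\subset\Supp G_1$, then $F_1\cdot C=0$ and
$\mu(C)\subset\Supp G$, so the second expression and (b) give
$N\cdot C\geq 0$. Hence $N$ is nef.
\end{step}

\begin{step}
Write $K_W+\Delta_W=\mu^*(K_Y+\Delta)+E_W$, where $(W,\Delta_W)$ is klt
and $E_W\geq 0$ is $\mu$-exceptional. Put
$$
L=\mu^*((k+1)D+H),\qquad\Phi=\mu^*E+E_W+F_1,\qquad\Theta=L+\Phi.
$$
Then $\Phi\geq 0$, $\mu_*\Phi\leq(k+1)E$, and
$$
\Theta=K_W+\Delta_W+(\mu^*A+N)+(d+1)\mu^*Q.
$$
Since $\mu^*A+N$ is nef and big, (A) gives a $\Theta$-minimal model
program $W\dashrightarrow W'$ over $S$ which ends with a minimal model
or a Mori fiber space.

Every extremal ray in this program, including a final one of fiber
type, has degree zero on the transform of $Q$. To see this, choose a
klt pair $(W,\Gamma)$ with $\Gamma\sim_{\Q}\Delta_W+\mu^*A+N$. Suppose
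that the claim holds for the first $i$ steps. Then $(W_i,\Gamma_i)$ is
klt, and the transform $Q_i$ of $\mu^*Q$ is nef and Cartier. The next
ray is therefore $(K_{W_i}+\Gamma_i)$-negative. For the curve $C$ given
by (B), we have
$$
(d+1)Q_i\cdot C<-(K_{W_i}+\Gamma_i)\cdot C\leq d+1.
$$
So $Q_i\cdot C=0$.
\end{step}

\begin{step}
Let $p$ and $q$ be the maps from a common resolution to $W$ and $W'$.
Let $\Theta'$ be the push-forward of $\Theta$, and put
$$
F'=q^*\Theta'-p^*L.
$$
Then $q_*F'$ is the push-forward of $\Phi$, so it is effective. By the
previous step, every curve $C$ contracted by $q$ satisfies
$p^*\mu^*Q\cdot C=0$. If $C$ is also rational, then
$F'\cdot C=-p^*L\cdot C\leq 0$ by (c). Theorem \ref{negativity} gives
$F'\geq 0$.

Suppose that $W'$ is a Mori fiber space. By (B), there is a rational
curve in a fiber through a general point of $W'$. Its strict transform
$C$ on the common resolution satisfies $p^*\mu^*Q\cdot C=0$ and
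$C\not\subset\Supp F'$. By (c),
$$
0>q^*\Theta'\cdot C=p^*L\cdot C+F'\cdot C\geq 0,
$$
which is impossible. So $W'$ is a minimal model, and
$p^*L+F'=q^*\Theta'$ is nef. Finally, $q^*\Theta'\leq p^*\Theta$ gives
$F'\leq p^*\Phi$, and hence $(\mu\circ p)_*F'\leq(k+1)E$. This proves
$(*)_{k+1}$.\qedhere
\end{step}
\end{proof}

\begin{thm}[Nefness theorem]\label{nefness}
Let $S$ be affine, and let $(Y,B_Y)$ be locally effective over $X$ by
means of $f:Y\to X$. Let $D$ be an $\R$-Cartier $\R$-divisor and $Q$ a
nef Cartier divisor on $X$. If $f^*D$ and $f^*Q$ satisfy {\em (a)},
{\em (b)}, and {\em (c)} of {\em Proposition \ref{iteration}}, then
$f^*D$ is nef.
\end{thm}

\begin{proof}
The hypotheses persist on higher models. Suppose that $f^*D$ is not
nef. By \ref{subpair} and \ref{flatten}, we may assume that $f^*D$ is
negative on a covering family of a subvariety of codimension at most
one, and that all the maps $Y^\circ\to Y^\flat$ are morphisms. Take $F$
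as in Proposition \ref{iteration}.

On a chart $Y^\circ$, the divisor $f^*D$ is numerically trivial over
$Y^\flat$. As $Y^\circ\to Y$ is \'etale, the pull-back of $F$ is then
nef in codimension one over $Y^\flat$. It is also effective and
exceptional, so it vanishes by Lemma \ref{exceptional} (1). Thus $F=0$,
and $f^*D$ is nef in codimension one. This contradicts the existence of
the covering family.
\end{proof}

\begin{cor}\label{cor-nef}
In the setting of {\em Theorem \ref{main}}, let $M$ be a nef
$\R$-Cartier $\R$-divisor and let $Q$ be a nef Cartier divisor. Assume
that $D=\omega+M+(n+1)Q$ is nef on $\Nlc(X,B)$ and is non-negative on
every rational curve $C$ with $Q\cdot C=0$. Then $D$ is nef.
\end{cor}

\begin{proof}
The statement is local on $S$. Apply Theorem \ref{nefness} to a
projective resolution of $(X,B)$.
\end{proof}

The case where $M=0$ and $(X,B)$ is lc is Theorem \ref{main} (5).

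\section{Cone theorem}\label{sec-cone}

In this section we treat a divisor $D$ which is not assumed to be the
sum of $\omega$ and a nef divisor. We only require $\omega$ to be
uniformly negative on the curves on which $D$ is negative. We need two
lemmas.

\begin{lem}\label{degree}
Let $Z$ be an integral algebraic space proper over $S$, with a degree
function. Then there are a projective birational morphism
$\nu:Z'\to Z$ with $Z'$ projective over $S$, an effective Cartier
divisor $F$ such that $-F$ is $\nu$-ample, an ample $\Q$-divisor $H'$
on $Z'$, and a constant $c>0$ with the following property. If a curve
$C'\subset Z'$ maps onto a curve $C\subset Z$, then
$$
(F+H')\cdot C'\leq c\deg(C'/C)\,\|C\|.
$$
\end{lem}

\begin{proof}
By Chow's lemma in the form \cite[Tag 088U]{stacks}, some blow-up $Z'$
of $Z$ is projective over $S$. Let $F$ be its exceptional Cartier
divisor, and choose $H'$ so small that $-F-H'$ is $\nu$-ample. Let
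$\gamma:W\to Z$ and $H$ define the degree function. For $c\gg 0$, the
divisor $cH-F-H'$ is ample on $W\times_ZZ'$. Given a curve
$\Gamma\subset W$ over $C$, intersect this divisor with a curve in
$\Gamma\times_CC'$. We obtain
$$
\frac{(F+H')\cdot C'}{\deg(C'/C)}\leq
c\,\frac{H\cdot\Gamma}{\deg(\Gamma/C)}.
$$
Now take the infimum over $\Gamma$.
\end{proof}

\begin{lem}\label{two}
Let $D$ and $M$ be $\R$-Cartier $\R$-divisors on a normal variety $Z$
projective over $S$. Assume that there is no curve on which both are
negative. Then $tD+(1-t)M$ is pseudo-effective for some $t\in[0,1]$.
\end{lem}

\begin{proof}
Pseudo-effectivity can be checked on a resolution of a very general
fiber of the Stein factorization of $Z\to S$. So we may assume that $Z$
is smooth and projective of dimension $d\geq 1$ and that $S$ is a
point. Suppose that the conclusion fails, and let $H$ be ample. Then
the set of $(a,b)\in\R_{\geq 0}^2$ such that $H+aD+bM$ is
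pseudo-effective is compact. Hence the function $ab\vol(H+aD+bM)$
attains a positive maximum on $\R_{\geq 0}^2$. At such a point, $a,b>0$
and $L=H+aD+bM$ is big.

By \cite[Theorem A]{bfj}, the volume is differentiable at $L$ with
differential $d\langle L^{d-1}\rangle$. Here $\langle L^{d-1}\rangle$
is a limit of classes $\mu_*(A^{d-1})$, where $A$ is nef on a smooth
projective birational model $\mu:Z'\to Z$. At the maximum we get
$$
d\langle L^{d-1}\rangle\cdot D=-\frac{\vol(L)}{a}<0,\qquad
d\langle L^{d-1}\rangle\cdot M=-\frac{\vol(L)}{b}<0.
$$
So $D$ and $M$ are both negative on some class $\mu_*(A^{d-1})$, and we
may take $A$ ample and rational. By Bertini's theorem, this class is a
positive multiple of the class of an integral curve. This is a
contradiction.
\end{proof}

The following statement is formulated so that it passes to components
of coefficient one.

\begin{thm}\label{key}
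Let $S$ be affine and let $D$ be an $\R$-Cartier $\R$-divisor on $X$
which is non-negative on all rational curves. Let $(Y,B_Y)$ be locally
effective over $X$, and assume that $f:Y\to X$ factors as
$$
Y\overset{h}{\longrightarrow}Z\overset{g}{\longrightarrow}X,
$$
where $g$ is a projective morphism of algebraic spaces. Let
$\Omega\in\Pic(Z)\otimes\R$. Assume that
\begin{itemize}
\item[(i)] $f^*D$ is nef on $\Supp B_Y^{>1}$,
\item[(ii)] $K_Y+B_Y\equiv h^*\Omega$, and
\item[(iii)] $-\Omega$ is $g$-ample, and there is a degree function on
$Z$ such that $\Omega\cdot C+\|C\|\leq 0$ for every curve $C$ with
$g^*D\cdot C<0$.
\end{itemize}
Then $f^*D$ is nef.
\end{thm}

\begin{proof}
We use induction on $\dim Y$, the case of a point being trivial. We may
always pass to a higher model of $(Y,B_Y)$.

\setcounter{step}{0}
\begin{step}\label{k1}
We show that $f^*D$ is nef on every component $T$ of $B_Y$ of
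coefficient one. If $f(T)\subset f(\Supp B_Y^{>1})$, this follows from
(i). Otherwise Proposition \ref{adjunction} applies, by (ii) and (iii).
So $(T,B_T)$ is locally effective over $X$. It satisfies (i), (ii), and
(iii) with the same $Z$ and $\Omega$, and we conclude by induction.
\end{step}

\begin{step}\label{k2}
Let $G\geq 0$ be an $\R$-divisor on $Y$ with $G\equiv h^*\Xi$, and
assume that $\Omega+s\Xi$ satisfies (iii) for every $s\in[0,1)$. Pass
to a higher model on which $\Supp B_Y\cup\Supp G$ has simple normal
crossings. We claim that $f^*D$ is nef on $\Supp(B_Y+G)^{>1}$.

Suppose not. Consider the components of $(B_Y+G)^{>1}$ on which $f^*D$
is not nef. By (i), each of them has coefficient one in $B_Y+sG$ for a
unique $s\in[0,1)$. Choose such a component $T$ with $s$ minimal. By
minimality, $(Y,B_Y+sG)$ satisfies (i). So it satisfies all the
hypotheses of the theorem, with $\Omega+s\Xi$ in place of $\Omega$.
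Step \ref{k1} shows that $f^*D$ is nef on $T$, a contradiction.
\end{step}

\begin{step}\label{k3}
We reduce to the case where $Z$ is projective over $S$. First replace
$Z$ by $h(Y)$. Take $\nu$, $F$, $H'$, and $c$ as in Lemma \ref{degree}.
We may assume that $h$ lifts to $h':Y\to Z'$ and that
$\Supp B_Y\cup\Supp h'^*F$ has simple normal crossings. For
$0<\delta\ll 1$, put
$$
B'_Y=B_Y+\delta h'^*F,\qquad\Omega'=\nu^*\Omega+\delta F.
$$
A component of $B'_Y$ of coefficient $>1$ has coefficient $\geq 1$ in
$B_Y$. So $B'_Y$ satisfies (i) by Step \ref{k1}. The class $-\Omega'$
is ample over $X$. If $D$ is negative on a curve $C'\subset Z'$, then
$C=\nu(C')$ is a curve, and
$$
(\Omega'+\delta H')\cdot C'\leq
\deg(C'/C)\,(\Omega\cdot C+\delta c\|C\|)\leq 0.
$$

We replace $B_Y$, $\Omega$, and $Z$ by $B'_Y$, $\Omega'$, and the
normalization of $Z'$. Now $Z$ is a normal variety projective over $S$,
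and $h$ is surjective. Put $D_Z=g^*D$. There is a small ample
$\Q$-divisor $H$ on $Z$ such that $-(\Omega+H)$ is $g$-ample and
$$
(\Omega+2H)\cdot C\leq 0\quad\text{whenever}\quad D_Z\cdot C<0.
$$
By Lemma \ref{two}, either $D_Z$ is pseudo-effective, or
$aD_Z-\Omega-2H$ is pseudo-effective for some $a\geq 0$.
\end{step}

\begin{step}
Assume that $D_Z$ is pseudo-effective, and suppose that $f^*D$ is not
nef. By \ref{subpair}, we may assume that $f^*D$ is negative on a
covering family $\{C\}$ of a subvariety $T$ of codimension at most one.
Since $f^*D$ is pseudo-effective, $T$ is a divisor.

For $b>0$, the class $\Xi_b=bD_Z+H$ is big. So $h^*\Xi_b\equiv G_b$ for
some $G_b\geq 0$. Let $m_b$ be the coefficient of $T$ in $G_b$. Then
$$
m_b\,T\cdot C\leq G_b\cdot C=b\,f^*D\cdot C+h^*H\cdot C.
$$
The right hand side tends to $-\infty$ as $b\to\infty$, so
$m_b\to\infty$. Choose $b$ such that $T$ has coefficient $>1$ in
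$B_Y+G_b$. By the choice of $H$, the class $\Omega+s\Xi_b$ satisfies
(iii) for every $s\in[0,1]$. Step \ref{k2} shows that $f^*D$ is nef on
$T$, a contradiction.
\end{step}

\begin{step}
Assume that $aD_Z-\Omega-2H$ is pseudo-effective. Then
$\Xi=aD_Z-\Omega$ is big, and after increasing $a$ slightly we may
assume that $a>0$. Choose $G\geq 0$ with $G\equiv h^*\Xi$. For
$s\in[0,1)$, the class
$$
\Omega+s\Xi=(1-s)\Omega+saD_Z
$$
satisfies (iii). By Step \ref{k2}, after passing to a higher model,
$f^*D$ is nef on $\Supp(B_Y+G)^{>1}$. The sub-pair $(Y,B_Y+G)$ is
locally effective over $X$, and
$$
K_Y+B_Y+G\equiv af^*D.
$$
Theorem \ref{nefness}, applied to $aD$ and $Q=0$, shows that $f^*D$ is
nef.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of {\em Theorem \ref{main} (1)}]
Let $D$ be an $\R$-Cartier $\R$-divisor which is non-negative on the
three kinds of curves listed. By duality, it suffices to show that $D$
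is nef. Note that $D$ is nef on $\Nlc(X,B)$ and non-negative on all
rational curves, and that every curve $C$ with $D\cdot C<0$ satisfies
$\omega\cdot C+\|C\|\leq 0$. We may assume that $S$ is affine. Now
apply Theorem \ref{key} to a projective resolution of $(X,B)$, with
$Z=X$ and $\Omega=\omega$. Since $g$ is the identity, $-\Omega$ is
$g$-ample.
\end{proof}

\begin{proof}[Proof of {\em Corollary \ref{cor-big}}]
Use the degree function defined by $\gamma$ and $H$. If
$C\not\subset\gamma(\Supp G)$, then $G\cdot\Gamma\geq 0$ for every
curve $\Gamma$ over $C$, so $\|C\|\leq-\omega\cdot C$. Hence all the
curves in Theorem \ref{main} (1) (i) lie in $\gamma(\Supp G)$.
\end{proof}

For (2) we use the following form of duality. Some care is needed
because $\NE(X/S)$ may contain lines.

\begin{lem}\label{duality}
Let $\mathcal R$ be a set of curves on $X$. Assume that $\omega+M$ is
nef for every nef class $M$ such that $\omega+M$ is nef on $\Nlc(X,B)$
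and non-negative on $\mathcal R$. Then the formula in {\em Theorem
\ref{main} (2)} holds with $C_j$ running through $\mathcal R$.
\end{lem}

\begin{proof}
Otherwise there is a non-nef class $D$ which is non-negative on the
right hand side. Being non-negative on $\NE(X/S)_{\omega\geq 0}$, it
lies in the closure of $\mathcal K=\Nef(X/S)+\R_{\geq 0}\,\omega$. If
$-\omega$ is not nef, then $\mathcal K$ is closed. If $-\omega$ is nef,
then $\mathcal K$ and $\Nef(X/S)$ have the same linear span. In that
case, take $A$ in the relative interior of $\Nef(X/S)$. It lies in the
relative interior of $\mathcal K$, and we replace $D$ by
$D+\varepsilon A\in\mathcal K$ for $0<\varepsilon\ll 1$.

In both cases $D\in\mathcal K$. As $D$ is not nef, it is a positive
multiple of $\omega+M$ with $M$ nef. This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of {\em Theorem \ref{main} (2)}]
Apply Lemma \ref{duality} to the set of $\omega$-negative rational
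curves. Its assumption is Corollary \ref{cor-nef} with $Q=0$. These
curves have only countably many numerical classes.
\end{proof}

\section{Lengths of extremal rays}\label{sec-length}

We bound lengths by transporting the problem to a projective model with
the same log canonical class. Throughout this section, $X$, $B$, and
$\pi$ are as in Theorem \ref{main}.

\begin{prop}\label{model}
Let $S$ be affine and let $A$ be a nef $\R$-Cartier $\R$-divisor on
$X$. Let $\mathcal U$ be the space of $\R$-Cartier $\R$-divisors which
have degree zero on every rational curve $C$ with $A\cdot C=0$. Assume
that $\omega\in\mathcal U$. Take a projective resolution $f:Y\to X$ of
$(X,B)$, and write $B_Y=\Delta+G-E$ with $G=B_Y^{>1}$ and
$E=-B_Y^{<0}$.

Then there is a birational contraction $Y\dashrightarrow Y'$ to a
variety projective over $S$ with the following properties, where primes
denote push-forwards.
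\begin{itemize}
\item[(1)] $(Y',\Delta')$ is $\Q$-factorial and dlt.
\item[(2)] For every $L\in\mathcal U$, the divisors $L$ and
$L':=(f^*L)'$ have the same pull-back to a common resolution.
\item[(3)] Either $E'=0$, or there is an extremal contraction of fiber
type on $Y'$ whose ray $R$ satisfies $G'\cdot R>0$ and $L'\cdot R=0$
for all $L\in\mathcal U$.
\end{itemize}
\end{prop}

\begin{proof}
Let $H$ be a general effective ample $\Q$-divisor on $Y$. We take it so
small that $(Y,\Delta+H)$ is dlt and that the conclusion of Lemma
\ref{exceptional} (2) holds with $\varepsilon=1$ on every chart over
$U$. For $t>0$, we use (A) to run a minimal model program
$Y\dashrightarrow Y'$ over $S$ for
$$
K_Y+\Delta+H+tf^*A=f^*(\omega+tA)+E-G+H.
$$

\setcounter{step}{0}
\begin{step}
We show that, for $t\gg 0$, the transform of $A$ has degree zero on
every ray of the program, including a final ray of fiber type.

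Write $f^*A=\sum\alpha_jD_j$, where the $D_j$ are Cartier and the real
numbers $\alpha_j$ are linearly independent over $\Q$. Choose $c>0$
such that all $H\pm cD_j$ are ample. Choose klt boundaries
$\Gamma^0\sim_{\R}\Delta+H$ and
$\Gamma_j^{\pm}\sim_{\R}\Delta+H\pm cD_j$.

Suppose that the claim holds for the first $i$ steps. By linear
independence, these steps have degree zero on every $D_j$. So on the
$i$-th model $Y_i$, the $D_j$ are still Cartier, $A$ is still nef, and
all the chosen boundaries are still klt. (We omit the notation for
transforms.) Let $C$ be a curve in the next ray of least degree with
respect to an ample divisor. Then $(K_{Y_i}+\Gamma^0)\cdot C<0$. By
(B), $(K_{Y_i}+\Gamma)\cdot C\geq-(n+1)$ for each of the chosen
boundaries $\Gamma$. Subtracting gives
$$
|D_j\cdot C|\leq(n+1)/c.
$$
Hence $A\cdot C$ belongs to a finite set which depends on neither $i$
nor $t$. We also have $0\leq tA\cdot C<n+1$. So $A\cdot C=0$ if $t$ is
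large.
\end{step}

\begin{step}
Fix such a $t$. Every step is a step for $K_Y+\Delta+H$, which gives
(1). Suppose that (2) holds on $Y_i$. By (B) and (C), the next ray is
spanned by the image of a rational curve on a common resolution of $Y$
and $Y_i$. The image of that curve in $X$ is a point or a rational
curve on which $A$ has degree zero. So every $L\in\mathcal U$ has
degree zero on the ray. By induction, (2) holds on $Y'$.

If $Y'$ is a minimal model, then $E'=0$ by \ref{codim-one} and Lemma
\ref{exceptional} (2), applied on the charts. If $Y'$ is a Mori fiber
space with ray $R$, then $L'\cdot R=0$ for all $L\in\mathcal U$, as we
have just seen. Thus $(E'-G'+H')\cdot R<0$. Since $E'+H'$ is effective
and $R$ is of fiber type, we get $G'\cdot R>0$.\qedhere
\end{step}
\end{proof}

\begin{thm}\label{length}
Assume that $\omega\cdot C=0$ for every rational curve $C$ with
$-[C]\in\NE(X/S)$. Let $M$ be a nef class such that $L=\omega+M$ is nef
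on $\Nlc(X,B)$ but is not nef. Then there is a rational curve $C$ with
$L\cdot C<0$ and $0<-\omega\cdot C\leq n+1$.
\end{thm}

\begin{proof}
Choose $A$ in the relative interior of $\Nef(X/S)$. A curve $C$ has
$A\cdot C=0$ if and only if all nef classes vanish on it, that is, if
and only if $-[C]\in\NE(X/S)$. So $\omega$, $M$, and $L$ have degree
zero on every rational curve with $A\cdot C=0$. Keeping this $A$, we
shrink $S$ to an affine open set over which $L$ is still not nef, and
apply Proposition \ref{model}. By part (2) of that proposition, $M'$ is
nef, $L'$ is not nef, and $L'$ is nef on $\Supp G'$.

Suppose that the second alternative in Proposition \ref{model} (3)
holds. Then $L'$ is numerically a pull-back from the base of the
contraction, and $\Supp G'$ maps onto that base. So $L'$ is nef, a
contradiction. Therefore $E'=0$ and
$$
\omega'=K_{Y'}+\Delta'+G'.
$$

Choose an extremal ray $R$ of $\NE(Y'/S)$ with $L'\cdot R<0$. The cone
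$\NE(Y'/S)$ is the sum of $\NE(Y'/S)_{G'\geq 0}$ and the closed cone
spanned by the curves in $\Supp G'$. Since $L'$ is non-negative on the
latter, we have $G'\cdot R\geq 0$. Hence
$$
(K_{Y'}+\Delta')\cdot R=(L'-M'-G')\cdot R<0.
$$
By (B), $R$ is spanned by a rational curve $C'$ with
$$
-\omega'\cdot C'\leq-(K_{Y'}+\Delta')\cdot C'\leq n+1.
$$
Lift $C'$ birationally to a common resolution by (C). The lift is not
contracted in $X$, because $L'\cdot C'<0$. So its push-forward to $X$
is $eC$, where $C$ is a rational curve and $e\geq 1$. By Proposition
\ref{model} (2), $C$ has the required properties.
\end{proof}

\begin{proof}[Proof of {\em Theorem \ref{main} (3) and (4)}]
Part (3) follows from Theorem \ref{length} and Lemma \ref{duality}.

Assume that $\NE(X/S)$ contains no line. A curve with
$-[C]\in\NE(X/S)$ is then numerically trivial, so (3) applies. There is
a class $A$ which is positive on $\NE(X/S)\setminus\{0\}$; take any
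such class. The curves $C_j$ with $(\omega+A)\cdot C_j<0$ satisfy
$A\cdot C_j<n+1$. So they have only finitely many classes, say
$[C_1],\ldots,[C_r]$. A finite sum of closed convex subcones of a
closed convex cone without lines is closed. Hence
$$
\NE(X/S)=\NE(X/S)_{\omega+A\geq 0}+\NE(X/S)_{\Nlc(X,B)}
+\sum_{j=1}^r\R_{\geq 0}[C_j].
$$
So an $(\omega+A)$-negative extremal ray not contained in
$\NE(X/S)_{\Nlc(X,B)}$ is spanned by one of $C_1,\ldots,C_r$. Every
$R_j$ is of this kind if $A$ is small enough. Finally, a closed convex
cone without lines is the sum of its extremal rays. This gives the
formula in (4).
\end{proof}

\begin{proof}[Proof of {\em Theorem \ref{main} (6)}]
The number $\lambda$ is the maximum of the corresponding numbers for a
finite affine cover of $S$. So we may assume that $S$ is affine. Put
$B_\lambda=B+\lambda H$ and $A=K_X+B_\lambda$. Let $\mathcal E$ be the
smallest affine space of divisors defined over $\Q$ which contains
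$B_\lambda$. For $B^*\in\mathcal E$, the divisor $K_X+B^*$ is
$\R$-Cartier and has degree zero on every curve with $A\cdot C=0$,
since these are affine conditions defined over $\Q$.

Apply Proposition \ref{model} to the lc pair $(X,B_\lambda)$ and $A$.
As $G=0$, we get $E'=0$. Writing $(K_X+B^*)'=K_{Y'}+\Delta^*$ defines
an affine map $B^*\mapsto\Delta^*$ on $\mathcal E$. It is defined over
$\Q$ and sends $B_\lambda$ to $\Delta'$. By Shokurov's polytope theorem
\cite[Proposition 3.2]{birkar}, the boundaries $\Delta^*$ supported on
a fixed divisor such that $(Y',\Delta^*)$ is lc and $K_{Y'}+\Delta^*$
is nef form a rational polytope. Its inverse image in $\mathcal E$ is a
rational polyhedron containing $B_\lambda$. Therefore
$$
A=\sum r_i(K_X+B_i),
$$
where $r_i>0$ and each $K_X+B_i$ is a nef $\Q$-Cartier $\Q$-divisor.

Let $Q$ be a Cartier multiple of $\sum(K_X+B_i)$. Then $Q\cdot C=0$
implies $A\cdot C=0$, and $sA-(n+1)Q$ is nef for $s\gg 0$. If
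$\omega+(n+1)Q$ were nef, then
$$
\omega+sA=(1+s)\Big(\omega+\frac{s\lambda}{1+s}H\Big)
$$
would be nef, contrary to the definition of $\lambda$. So Theorem
\ref{main} (5) gives the required curve.
\end{proof}

\section{Remaining questions}\label{sec-final}

Two parts of \cite[Theorem 1.1]{fujino} are not fully extended here.

\begin{say}[Lengths]
Let $(X,B)$ be lc, and suppose that the relative interior of
$\Nef(X/S)$ contains the class of a Cartier divisor $Q$. Theorem
\ref{main} (5) gives two cases. If $\omega+(n+1)Q$ is nef, then
$\omega$ is a difference of nef classes, and Theorem \ref{main} (3)
gives the bound $n+1$. Otherwise there is a rational curve $C$ with
$\omega\cdot C<0$ and $-[C]\in\NE(X/S)$, and then
$$
\NE(X/S)=\NE(X/S)_{\omega\geq 0}+\R_{\geq 0}[C].
$$
We do not know whether this single curve can be chosen with
$-\omega\cdot C\leq n+1$, or with any bound depending only on $n$.
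Bend-and-break does not settle this even for smooth $X$. Breaking $C$
may produce a component of larger length, and there is no ample divisor
to make the process stop.
\end{say}

\begin{say}[Contractions]
The contraction theorem in \cite[Theorem 1.1 (4)]{fujino} concerns
faces which meet $\NE(X/S)_{\omega\geq 0}$ only in the origin. No such
face exists if $\NE(X/S)$ contains a line. By Kleiman's criterion
\cite[Chapter IV]{kleiman}, this is the case for every non-projective
complete $\Q$-factorial variety. For non-projective $\pi$ as in Theorem
\ref{main} (4), we do not claim that the rays $R_j$ can be contracted.
\end{say}

\end{document}
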